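\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\IIi}{$\mathrm{II}_1$ }
\newcommand{\nm}[1]{\left\|#1\right\|}
\newcommand{\hs}[1]{\left\|#1\right\|_{\mathrm{HS}}}
\newcommand{\tc}[1]{\left\|#1\right\|_{\mathrm{Tr}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\Aa}{\mathcal A}
\newcommand{\vt}{\mathbin{\overline\otimes}}

\title{Simple masas in subfactors and crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
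We show that the class of separable \IIi factors with a simple masa, the s-thin factors of S.~Popa, is closed under passing to finite index subfactors and extensions, and under crossed products by outer actions of arbitrary countable groups. It contains every separable \IIi factor with a regular hyperfinite \IIi subfactor.

These results come from a zero--one law. We attach to a \IIi factor $M$ a number $\kappa(M)\in[0,1]$, which records how much of an arbitrary finite subset of $L^2(M)$ can be given multiplicity one. We prove that $\kappa(M)=1$ if $M$ has a simple masa, and that $\kappa(M)=0$ otherwise. In particular, every weak s-thin factor is s-thin.
\end{abstract}

\section{Introduction}\label{Intro}
A maximal abelian self-adjoint subalgebra (masa) $A$ of a \IIi factor $M$ acts on $L^2(M)$ from both sides, and in 1960 L.~Puk\'anszky \cite{Puk} used the multiplicity of this action to tell masas apart. Following M.~Takesaki \cite{Tak}, $A$ is called \emph{simple} when the two actions generate a maximal abelian algebra of operators, or equivalently when its Puk\'anszky invariant is $\{1\}$. Cartan masas are simple \cite{FM}, as are certain singular masas of the hyperfinite \IIi factor $R$. On the other hand, L.~Ge \cite{Ge} used free entropy to show that the free group factors have no simple masas; see also \cite{Dyk,GP}.

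The separable factors which do have a simple masa were studied by S.~Popa \cite{Popa}, who calls them \emph{s-thin}. He characterised them by a local condition: every finite partition of the identity has a refinement $B$ such that a given finite set lies close to the span of $B\xi B$, for a single vector $\xi$. He showed that the class is closed under amplifications and inductive limits, and that each of its members has uncountably many singular simple masas, no two of them unitarily conjugate. A.~S.~Krogager and S.~Vaes \cite{KV} then produced s-thin factors with no Cartan masa.

This work leaves open the behaviour of the class under finite index inclusions and crossed products. The difficulty is that a simple masa need bear no relation to a given subfactor or group action. Our first objective is to settle both questions.

\begin{thm}\label{Main1}
Let $N\subset M$ be separable \IIi factors.
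\begin{enumerate}[(i)]
\item If $[M:N]<\infty$, then $N$ has a simple masa if and only if $M$ does.
\item Suppose that $N$ is regular and irreducible in $M$, as happens when $M=N\rtimes G$ for an outer action of a countable group $G$. If $N$ has a simple masa, then $N$ contains a simple masa of $M$.
\end{enumerate}
\end{thm}

Our second objective is a counterpart to the simplicity of Cartan masas, in which the regular subalgebra is of type $\mathrm{II}_1$. Nothing is assumed about its relative commutant, so the factors concerned need not have Cartan masas \cite{OP}.

\begin{thm}\label{Main2}
A separable \IIi factor has a simple masa whenever it has a regular subfactor isomorphic to $R$ or, more generally, a regular von Neumann subalgebra of the form $Q\vt R$.
\end{thm}

To prove these theorems we introduce an invariant $\kappa(M)\in[0,1]$. It is defined with positive operators in place of projections, which makes it easy to estimate, and Theorem \ref{Law} shows that any positive lower bound for it produces a simple masa. It follows that the refinement requirement can be dropped from Popa's local condition: his \emph{weak s-thin} factors are all s-thin. This was known under an additional hypothesis \cite[Corollary 3.8]{Popa}. We do not know whether every separable factor with property $\Gamma$, or every tensor product of two separable \IIi factors, is s-thin.

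Our masas are built by refining partitions one minimal projection at a time, as in the work of R.~J.~Tauer \cite{Tauer} and Popa \cite{Popa81,Popa}. The refinements are found using the double ergodicity theorem of S.~Das and J.~Peterson \cite{DP} and several ideas from quantum information theory. Lowering multiplicity by repeated measurement is akin to the purification of quantum trajectories \cite{MK}. The fourth moment estimate in Proposition \ref{Sep} is a Gaussian form of one due to W.~Matthews, S.~Wehner and A.~Winter \cite{MWW}. Lemma \ref{Greedy} is in the spirit of the simulation of general measurements by projective ones \cite{KO}, though its proof is different. For Theorem \ref{Main2} we also use the instantaneous non-local measurements of L.~Vaidman \cite{Vaid}, in the form given by S.~Beigi and R.~K\"onig \cite{BK}.

Section \ref{Prelim} fixes notation and records the results we quote. In section \ref{Kappa} we define $\kappa$, and in section \ref{Separate} we show that its positivity allows orthogonal vectors to be separated by a definite amount. The zero--one law is proved in section \ref{ZeroOne}, where we deduce part (i) of Theorem \ref{Main1}. Regular inclusions are treated in section \ref{Regular}.

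\section{Preliminaries}\label{Prelim}
Throughout, $M$, $N$ and $Q$ are von Neumann algebras with separable predual and a fixed faithful normal tracial state $\tau$. Subalgebras are unital, $\mathbb E_N$ is the trace-preserving conditional expectation onto $N$, and $J$ is the conjugation on $L^2(M)$. A subalgebra is \emph{regular} in $M$ if the unitaries normalising it generate $M$. A masa $A\subset M$ is \emph{simple} if $\Aa=(A\cup JAJ)''$ is maximal abelian in $\mathbb B(L^2(M))$, or equivalently if $\Aa$ has a cyclic vector. Bimodules are normal Hilbert bimodules. We write $\hs{\cdot}$ and $\tc{\cdot}$ for the Hilbert--Schmidt and trace norms of operators between Hilbert spaces.

A \emph{resolution} is a finite family of positive operators with sum $1$, and a \emph{partition} is a resolution consisting of projections.

\begin{dfn}
A \emph{measurement} $\Omega$ in $N$ consists of two finite families $(k_i)$ and $(l_j)$ in $N$ with $\sum_ik_i^*k_i=\sum_jl_jl_j^*=1$. Its \emph{outcomes} are the pairs $\omega=(i,j)$. For a vector $x$ in any $N$-bimodule, write
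$$
K_\omega x=k_ixl_j.
$$
\end{dfn}

We have $\sum_\omega K_\omega^*K_\omega=1$. The inner products $\ip{K_\omega x}{K_\omega y}=\ip{a_ixb_j}{y}$ depend only on the resolutions $a_i=k_i^*k_i$ and $b_j=l_jl_j^*$, and any two resolutions give a measurement on taking square roots. Following $\Omega$ by a second measurement $\Omega'$ gives the measurement $\Omega'\Omega$, with families $(k'_{i'}k_i)$ and $(l_jl'_{j'})$.

The extent to which two vectors fail to be parallel is given by their area
$$
|x\wedge y|=\left(\nm{x}^2\nm{y}^2-|\ip{x}{y}|^2\right)^{1/2},
$$
the square root of the determinant of their Gram matrix. A \emph{list} is a finite family $\F=((x_\alpha,y_\alpha))_\alpha$ of pairs of vectors in a bimodule. Put
$$
\delta(\F)=\sum_\alpha|x_\alpha\wedge y_\alpha|,\qquad
\delta_\Omega(\F)=\sum_{\alpha,\omega}|K_\omega x_\alpha\wedge K_\omega y_\alpha|,
$$
and write $\delta_\Omega(x,y)$ when the list has one member.

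\begin{lem}\label{Area}
The quantity $\delta_\Omega(x,y)$ is a seminorm in each variable, and is unchanged when a matrix in $SL_2(\C)$ is applied to the pair $(x,y)$. Moreover,
$$
\delta_{\Omega'\Omega}(x,y)\leq\delta_\Omega(x,y)\leq|x\wedge y|\leq\nm{x}\nm{y}.
$$
\end{lem}
\begin{proof}
The first two claims hold because $|x\wedge y|$ is a norm of the exterior product of $x$ and $y$. The Gram matrices of the pairs $(K_\omega x,K_\omega y)$ add up to that of $(x,y)$, and $\det^{1/2}$ is superadditive on positive $2\times2$ matrices by Minkowski's determinant inequality. This gives the middle inequality. Applying it to each pair $(K_\omega x,K_\omega y)$ gives the first.
\end{proof}

Call a pair \emph{balanced} if $x\perp y$ and $\nm{x}=\nm{y}$. Linearly dependent pairs contribute nothing to $\delta$ or $\delta_\Omega$, and every other pair can be balanced by a matrix in $SL_2(\C)$. When estimating these quantities we may therefore assume that all the pairs in a list are balanced.

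We shall twice use the following inequality for non-negative numbers $s_n,t_n$:
\begin{equation}\label{Hell}
\Big(2\sum_n\sqrt{s_nt_n}\Big)^2+\Big(\sum_n|s_n-t_n|\Big)^2\leq\Big(\sum_n(s_n+t_n)\Big)^2.
\end{equation}
This is the triangle inequality for the vectors $(2\sqrt{s_nt_n},|s_n-t_n|)$ in the plane.

Finally, we state the results of Popa and of Beigi and K\"onig that we need.

\begin{thm}[{\cite{Popa81}, \cite[Corollaries 1.2.3 and 3.8]{Popa}}]\label{PopaThm}
\leavevmode
\begin{enumerate}[(i)]
\item If $M$ is diffuse and $N\subset M$ satisfies $N'\cap M\subset N$, then $N$ contains a masa of $M$.
\item If a \IIi factor has a simple masa, then so do all its amplifications.
\end{enumerate}
\end{thm}

The hypothesis of (i) passes to the corners $pNp\subset pMp$, for projections $p\in N$. The masa can therefore be chosen to contain any given partition in $N$.

\begin{thm}[{\cite{Vaid,BK}}]\label{Inst}
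Let $(F_o)$ be a resolution in $\mathbb M_n\otimes\mathbb M_n$ and let $\epsilon>0$. There are $d\in\mathbb N$, resolutions $(A^i)$ and $(B^j)$ in $\mathbb M_n(\mathbb M_d)$, and a function $(i,j)\mapsto o(i,j)$ such that
$$
\Big\|F_o-\sum_{o(i,j)=o}F^{ij}\Big\|<\epsilon\quad\text{for every }o.
$$
Here $F^{ij}\in\mathbb M_n\otimes\mathbb M_n$ has entries $F^{ij}_{k'l',kl}=\mathrm{tr}\big(A^i_{k'k}(B^j_{l'l})^{\mathsf T}\big)$, where $\mathrm{tr}$ is the normalised trace on $\mathbb M_d$ and $\mathsf T$ is the transpose.
\end{thm}

The matrix $F^{ij}$ is the compression of $A^i\otimes B^j$ by the maximally entangled vector in $\C^d\otimes\C^d$, which is how the result is phrased in \cite{BK}. It is used only in Proposition \ref{Tensor}.

\section{A numerical invariant}\label{Kappa}
We regard a finite family $x_1,\dots,x_r$ in $L^2(N)$ as the operator $X:\C^r\to L^2(N)$ with $Xe_s=x_s$.

\begin{dfn}
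Define
$$
\kappa(N)=\inf_{X\neq0}\ \sup_\Omega\ \frac{\sum_\omega\nm{K_\omega X}^2}{\hs{X}^2},
$$
where $X$ runs over the finite families in $L^2(N)$ and $\Omega$ over the measurements in $N$.
\end{dfn}

The numerator uses the operator norm. Thus $\nm{K_\omega X}^2$ is the largest value of $\sum_s|\ip{K_\omega x_s}{\xi}|^2$ over unit vectors $\xi$, and the difference
\begin{equation}\label{Defect}
\Delta_\Omega(X)=\hs{X}^2-\sum_\omega\nm{K_\omega X}^2
\end{equation}
is the sum of the squared Hilbert--Schmidt distances from the $K_\omega X$ to the operators of rank at most one. In particular $0\leq\kappa(N)\leq1$, and $\kappa(N)=1$ precisely when $\inf_\Omega\Delta_\Omega(X)=0$ for every $X$. This description also shows that $\Delta_\Omega(\cdot)^{1/2}$ is $1$-Lipschitz for $\hs{\cdot}$, and that $\Delta_\Omega(XC)\leq\nm{C}^2\Delta_\Omega(X)$ for scalar matrices $C$.

\begin{lem}\label{Lower}
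Fix $d\in\mathbb N$. Suppose that for each finite set in $L^2(N)$ and each $\epsilon>0$ there are abelian von Neumann subalgebras $A,B\subset N$ and vectors $\xi_1,\dots,\xi_d$ such that the set lies within $\epsilon$ of the span of $\bigcup_mA\xi_mB$. Then $\kappa(N)\geq1/d$. In particular, $\kappa(N)=1$ if $N$ has a simple masa.
\end{lem}
\begin{proof}
We may take $A$ and $B$ to be finite dimensional. Their minimal projections form a measurement. If $X'$ has range in the span above, then each $K_\omega X'$ has rank at most $d$, so $\sum_\omega\nm{K_\omega X'}^2\geq\hs{X'}^2/d$. Every $X$ is a limit of such families $X'$, and the Lipschitz estimate finishes the proof.
\end{proof}

\begin{lem}\label{One}
If $\kappa(N)=1$, then $\inf_\Omega\delta_\Omega(\F)=0$ for every list $\F$ in $L^2(N)$.
\end{lem}
\begin{proof}
Let $X$ be the family of all the $x_\alpha$ and $y_\alpha$. Given $\Omega$, choose rank one projections $\pi_\omega$ with $\hs{\pi_\omega K_\omega X}=\nm{K_\omega X}$. For any vectors $x,y$, the vectors $\pi_\omega x$ and $\pi_\omega y$ are parallel, so
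$$
|x\wedge y|\leq\nm{x-\pi_\omega x}\nm{y}+\nm{x}\nm{y-\pi_\omega y}.
$$
Summing over the pairs $(K_\omega x_\alpha,K_\omega y_\alpha)$ and using the Cauchy--Schwarz inequality gives $\delta_\Omega(\F)\leq\Delta_\Omega(X)^{1/2}\hs{X}$.
\end{proof}

The next lemma shows the advantage of resolutions over partitions: they survive conditional expectations.

\begin{lem}\label{Index}
For a finite index inclusion $N\subset M$ of \IIi factors,
$$
\kappa(N)\geq[M:N]^{-2}\kappa(M).
$$
\end{lem}
\begin{proof}
Put $\lambda=[M:N]^{-1}$. The Pimsner--Popa inequality \cite{PP} states that $\mathbb E_N(a)\geq\lambda a$ for positive $a\in M$. If $(a_i)$ and $(b_j)$ are resolutions in $M$, then $(\mathbb E_N(a_i))$ and $(\mathbb E_N(b_j))$ are resolutions in $N$, and
$$
\mathbb E_N(a_i)J\mathbb E_N(b_j)J\geq\lambda^2a_iJb_jJ
$$
on $L^2(M)$. Let $X$ be a finite family in $L^2(N)\subset L^2(M)$. As $\nm{K_\omega X}^2=\nm{X^*a_iJb_jJX}$, passing to the expectations leaves each of these numbers at least $\lambda^2$ times as large as it was.
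\end{proof}

\section{Separating orthogonal vectors}\label{Separate}
We begin with the predual form of the double ergodicity theorem. For $H=L^2(N)$ the statement about fixed points in the proof below is due to Das and Peterson \cite{DP}, and it goes back to V.~Kaimanovich's theorem that bounded bi-harmonic functions on a group are constant \cite{Kai}. We need coefficients in an arbitrary bimodule, so we give the argument.

\begin{lem}\label{Average}
Let $H$ be an $N$-bimodule and let $\epsilon>0$. Let $\sigma_1,\dots,\sigma_r:H\to L^2(N)$ be trace class operators with $\Tr(\sigma_sT)=0$ for every bounded bimodule map $T:L^2(N)\to H$. Then there are unitaries $u_1,\dots,u_n\in N$ and a probability vector $(\mu_k)$ such that the unitaries $W_{kl}:\xi\mapsto u_k\xi u_l$ satisfy
$$
\Big\|\sum_{k,l}\mu_k\mu_lW_{kl}\sigma_sW_{kl}^*\Big\|_{\mathrm{Tr}}<\epsilon\quad\text{for every }s.
$$
\end{lem}
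\begin{proof}
Take a countable group $G$ of unitaries generating $N$, and a probability measure $\nu$ on $G$ of full support. Let $\Phi$ and $\Psi$ be the commuting contractions on the trace class operators $H\to L^2(N)$ obtained by averaging, with respect to $\nu$, conjugation by the left and right actions of $G$ respectively. The dual of this space consists of the bounded operators $T:L^2(N)\to H$, and $T$ is fixed by both adjoint maps when
$$
T\xi=\sum_h\nu(h)h^*T(h\xi)=\sum_h\nu(h)T(\xi h)h^*,\qquad\xi\in L^2(N).
$$

We claim that such a $T$ is a bimodule map. The bounded function $f(g)=g^*T(g)$ on $G$ satisfies
\begin{equation}\label{Harm}
f(g)=\sum_h\nu(h)f(hg)=\sum_h\nu(h)\,hf(gh)h^*.
\end{equation}
By the first equality,
$$
w(g):=\sum_k\nu(k)\nm{f(kg)-f(g)}^2=\sum_k\nu(k)\nm{f(kg)}^2-\nm{f(g)}^2.
$$
By the second equality and convexity, $w(g)\leq\sum_h\nu(h)w(gh)$. Setting $c_m=\sum_g\nu^{*m}(g)\nm{f(g)}^2$, we obtain
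$$
w(1)\leq\sum_g\nu^{*m}(g)w(g)=c_{m+1}-c_m
$$
for every $m$. The $c_m$ are bounded, so $w(1)=0$ and $f$ is a constant $\zeta$. Now (\ref{Harm}) and the strict convexity of $H$ give $h\zeta h^*=\zeta$ for all $h\in G$. Since $T(g)=g\zeta$ on $G$, the claim follows.

By the Hahn--Banach theorem, each $\sigma_s$ lies in the closed span of the ranges of $1-\Phi$ and $1-\Psi$. The Ces\`aro means $\Phi_m$ and $\Psi_m$ therefore satisfy $\tc{\Phi_m\Psi_m\sigma_s}\to0$. Both are averages with respect to $m^{-1}(\nu+\dots+\nu^{*m})$, and it remains to approximate this measure in norm by a finitely supported probability measure.
\end{proof}

The point of the following proposition is that its constant does not depend on the number of pairs.

\begin{prop}\label{Sep}
Suppose that $\kappa=\kappa(N)>0$, and let $H$ be an $N$-bimodule. Take finitely many $x_\alpha\in L^2(N)$ and $y_\alpha\in H$ with $\ip{Tx_\alpha}{y_\alpha}=0$ for every bounded bimodule map $T:L^2(N)\to H$. Then there is a measurement in $N$ with
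$$
\sum_{\alpha,\omega}\nm{K_\omega x_\alpha}\nm{K_\omega y_\alpha}\leq\Big(1-\frac{\kappa^2}{80000}\Big)\sum_\alpha\nm{x_\alpha}\nm{y_\alpha}.
$$
\end{prop}
\begin{proof}
After discarding pairs containing a zero vector and rescaling, we may assume that $\nm{x_\alpha}=\nm{y_\alpha}$ and $\sum_\alpha\nm{x_\alpha}^2=1$. Put $\epsilon=\kappa/20$. Apply Lemma \ref{Average} to the operators $\sigma_\alpha=\ip{\cdot}{y_\alpha}x_\alpha$, and define $X_\alpha$ and $Y_\alpha$ on $\C^n\otimes\C^n$ by
\begin{equation}\label{Spread}
X_\alpha(e_k\otimes e_l)=\sqrt{\mu_k\mu_l}\,u_kx_\alpha u_l,\qquad
Y_\alpha(e_k\otimes e_l)=\sqrt{\mu_k\mu_l}\,u_ky_\alpha u_l.
\end{equation}
Then $X_\alpha Y_\alpha^*$ is the average of $\sigma_\alpha$ appearing in that lemma, so we can arrange that $\sum_\alpha\tc{X_\alpha Y_\alpha^*}<\epsilon$.

The row $X=(X_\alpha)_\alpha$ has $\hs{X}=1$. By the definition of $\kappa$, there is a measurement $((k_i),(l_j))$ with
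\begin{equation}\label{Large}
\sum_{\alpha,\omega}\nm{K_\omega X_\alpha}^2\geq\sum_\omega\nm{K_\omega X}^2\geq\kappa-\epsilon.
\end{equation}
Fix $\alpha$ and $\omega$, write $S=K_\omega X_\alpha$ and $T=K_\omega Y_\alpha$, and let $D_{\alpha\omega}=S^*S-T^*T$. Then
$$
\hs{D_{\alpha\omega}}^2=\hs{S^*S}^2+\hs{T^*T}^2-2\hs{ST^*}^2,
$$
so that $\nm{S}^2\leq\hs{D_{\alpha\omega}}+\sqrt2\tc{ST^*}$. For any trace class $\sigma$ we have $\sum_\omega\tc{K_\omega\sigma K_\omega^*}\leq\tc{\sigma}$: this is the Cauchy--Schwarz inequality when $\sigma$ has rank one, and follows in general from the Schmidt decomposition. Applying it to $X_\alpha Y_\alpha^*$ and using (\ref{Large}) gives
\begin{equation}\label{Dlarge}
\sum_{\alpha,\omega}\hs{D_{\alpha\omega}}\geq\kappa-3\epsilon.
\end{equation}

Let $\gamma$ and $\gamma'$ be independent standard complex Gaussian vectors in $\C^n$, and put
$$
g=\sum_k\sqrt{\mu_k}\,\gamma_ku_k,\qquad g'=\sum_l\sqrt{\mu_l}\,\gamma'_lu_l.
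$$
Writing $\Ex$ for the mean, we have $\Ex(g^*g)=\Ex(g'g'^*)=1$. Consider the random variables
$$
Z_{\alpha\omega}=\nm{K_\omega(gx_\alpha g')}^2-\nm{K_\omega(gy_\alpha g')}^2=\ip{D_{\alpha\omega}(\gamma\otimes\gamma')}{\gamma\otimes\gamma'}.
$$
Dropping the subscripts and writing $\Tr_1,\Tr_2$ for the partial traces, Wick's formula gives
$$
\Ex Z^2=\hs{D}^2+\hs{\Tr_1D}^2+\hs{\Tr_2D}^2+(\Tr D)^2\geq\hs{D}^2.
$$
As $Z$ is a polynomial of degree at most four in Gaussian variables, hypercontractivity \cite[Chapter 5]{Janson} gives $(\Ex Z^4)^{1/4}\leq9(\Ex Z^2)^{1/2}$. H\"older's inequality then yields $\Ex|Z|\geq\hs{D}/81$. By (\ref{Dlarge}),
$$
\sum_{\alpha,\omega}\Ex|Z_{\alpha\omega}|\geq(\kappa-3\epsilon)/81>\kappa/100.
$$

By martingale convergence, we can divide $\C^n$ into finitely many Borel sets $C$ so that
\begin{equation}\label{Bias}
\sum_{\alpha,\omega}\sum_{C,C'}\big|\Ex\big(1_C(\gamma)1_{C'}(\gamma')Z_{\alpha\omega}\big)\big|>\kappa/100.
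\end{equation}
The operators
$$
a_{i,C}=\Ex\big(1_C(\gamma)\,g^*k_i^*k_ig\big),\qquad b_{j,C'}=\Ex\big(1_{C'}(\gamma')\,g'l_jl_j^*g'^*\big)
$$
form two resolutions in $N$, and these give the required measurement. Indeed, consider the numbers $s=\ip{a_{i,C}x_\alpha b_{j,C'}}{x_\alpha}$ and $t=\ip{a_{i,C}y_\alpha b_{j,C'}}{y_\alpha}$. Summing over all the indices, $\sum s=\sum t=1$, while the independence of $\gamma$ and $\gamma'$ identifies $\sum|s-t|$ with the left hand side of (\ref{Bias}). From (\ref{Hell}),
$$
\sum\sqrt{st}\leq\big(1-(\kappa/200)^2\big)^{1/2}\leq1-\kappa^2/80000,
$$
as required.
\end{proof}

\section{A zero--one law}\label{ZeroOne}
Our aim in this section is the following theorem.

\begin{thm}\label{Law}
Let $M$ be a separable \IIi factor. Then $\kappa(M)=1$ if $M$ has a simple masa, and $\kappa(M)=0$ otherwise.
\end{thm}

To build a masa we must pass from resolutions back to projections. This costs only a constant, which iteration will then recover.

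\begin{lem}\label{Greedy}
Let $\psi$ be a positive normal functional on a von Neumann algebra $Q$ with $\psi(1)\leq1$, and let $\phi_i$ be self-adjoint normal functionals with $-\psi\leq\phi_i\leq\psi$. If a resolution $(a_i)$ in $Q$ has $\sum_i\phi_i(a_i)\geq\beta>0$, then there are pairwise orthogonal projections $e_i\in Q$ with $\sum_i\phi_i(e_i)\geq\beta^3/32$.
\end{lem}
\begin{proof}
Take a maximal orthogonal family of non-zero projections $q$, each satisfying $\phi_{i(q)}(q)\geq\frac\beta2\psi(q)$ for some index $i(q)$. Let $e_i$ be the sum of those with $i(q)=i$, and put $e=\sum_ie_i$ and $f=1-e$. Then
$$
\sum_i\phi_i(e_i)\geq\tfrac\beta2\psi(e).
$$
By maximality and the spectral theorem, $\phi_i\leq\frac\beta2\psi$ on the positive part of $fQf$, so $\sum_i\phi_i(fa_if)\leq\beta/2$.

The hypothesis on $\phi_i$ gives $|\phi_i(v^*w)|\leq\psi(v^*v)^{1/2}\psi(w^*w)^{1/2}$ for $v,w\in Q$. Replacing $v,w$ by $a_i^{1/2}v,a_i^{1/2}w$ and summing,
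$$
\sum_i|\phi_i(v^*a_iw)|\leq\psi(v^*v)^{1/2}\psi(w^*w)^{1/2}.
$$
Since $a_i=fa_if+ea_i+fa_ie$, we obtain $\beta\leq\beta/2+2\psi(e)^{1/2}$. Thus $\psi(e)\geq\beta^2/16$, and the result follows.
\end{proof}

\begin{lem}\label{Proj}
For each $c\in(0,1)$ there is $c_1\in(0,1)$ with the following property. Let $N\subset M$, let $P$ be a partition in $N$, and let $\F$ be a list each of whose pairs lies in a corner $pL^2(M)q$ with $p,q\in P$. If some measurement $\Omega$ in $N$ has $\delta_\Omega(\F)\leq(1-c)\delta(\F)$, then there is a measurement $\Omega_1$, consisting of two partitions in $P'\cap N$, with $\delta_{\Omega_1}(\F)\leq(1-c_1)\delta(\F)$.
\end{lem}
\begin{proof}
Assume that the pairs are balanced and that $\sum_\alpha(\nm{x_\alpha}^2+\nm{y_\alpha}^2)=1$, so that $\delta(\F)=1/2$. For any measurement $\Theta$, let $s_{\alpha\omega}\geq t_{\alpha\omega}$ be the eigenvalues of the Gram matrix of $(K_\omega x_\alpha,K_\omega y_\alpha)$, and put $\beta_\Theta=\sum(s_{\alpha\omega}-t_{\alpha\omega})$. As $\sum(s_{\alpha\omega}+t_{\alpha\omega})=1$ and $\delta_\Theta(\F)=\sum\sqrt{s_{\alpha\omega}t_{\alpha\omega}}$, we have
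\begin{equation}\label{Gap}
1-\beta_\Theta\leq2\delta_\Theta(\F)\leq(1-\beta_\Theta^2)^{1/2}.
\end{equation}
The first inequality uses $t_{\alpha\omega}\leq\sqrt{s_{\alpha\omega}t_{\alpha\omega}}$, and the second is (\ref{Hell}). In particular $\beta_\Omega\geq c$.

Let $(a_i)$ and $(b_j)$ be the resolutions of $\Omega$. Replacing them by their images under $a\mapsto\sum_{p\in P}pap$ changes none of the Gram matrices, so we may suppose that they lie in $Q=P'\cap N$. For each $\alpha$ and $\omega=(i,j)$, apply a unitary $2\times2$ matrix to $(x_\alpha,y_\alpha)$ to obtain a pair $(x_{\alpha\omega},y_{\alpha\omega})$ with $\nm{K_\omega x_{\alpha\omega}}^2=s_{\alpha\omega}$ and $\nm{K_\omega y_{\alpha\omega}}^2=t_{\alpha\omega}$. For $a,b\in Q$, set
\begin{align*}
\phi_{ij}(a,b)&=\sum_\alpha\big(\ip{ax_{\alpha\omega}b}{x_{\alpha\omega}}-\ip{ay_{\alpha\omega}b}{y_{\alpha\omega}}\big),\\
\psi(a,b)&=\sum_\alpha\big(\ip{ax_\alpha b}{x_\alpha}+\ip{ay_\alpha b}{y_\alpha}\big).
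\end{align*}
Unitary changes of the pairs do not affect $\psi$, so $|\phi_{ij}(a,b)|\leq\psi(a,b)$ for positive $a,b$. Also $\psi(1,1)=1$ and $\sum_{i,j}\phi_{ij}(a_i,b_j)\geq c$.

Lemma \ref{Greedy}, applied to the functionals $\sum_j\phi_{ij}(\cdot,b_j)$ and $\psi(\cdot,1)$, gives orthogonal projections $e_i\in Q$ with $\sum_{i,j}\phi_{ij}(e_i,b_j)\geq c^3/32$. A second application, to $\sum_i\phi_{ij}(e_i,\cdot)$ and $\psi(1,\cdot)$, gives orthogonal projections $f_j\in Q$ with
$$
\sum_{i,j}\phi_{ij}(e_i,f_j)\geq\beta_1:=(c^3/32)^3/32.
$$
Complete $(e_i)$ and $(f_j)$ to partitions, forming a measurement $\Omega_1$. The diagonal entries of a self-adjoint $2\times2$ matrix differ by at most the difference of its eigenvalues, so $\beta_{\Omega_1}\geq\beta_1$. By (\ref{Gap}) we can take $c_1=\beta_1^2/2$.
\end{proof}

A masa requires the same partition on the left and on the right. We achieve this by giving each minimal projection just one of the two roles at every stage.

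\begin{prop}\label{Build}
Let $M$ be diffuse and let $N\subset M$ satisfy $N'\cap M\subset N$. Suppose that there is $c\in(0,1)$ such that every list $\F$ in $L^2(M)$ admits a measurement $\Omega$ in $N$ with $\delta_\Omega(\F)\leq(1-c)\delta(\F)$. Then $N$ contains a simple masa of $M$.
\end{prop}
\begin{proof}
For a partition $P$, write $\delta_P$ for the quantity associated to the measurement $(P,P)$. We first show that, given $x,y\in L^2(M)$ and $\epsilon>0$, each partition $P_0$ in $N$ has a refinement $P$ in $N$ with $\delta_P(x,y)<\epsilon$.

Theorem \ref{PopaThm} provides a masa $B$ of $M$ with $P_0\subset B\subset N$. As $P$ runs through increasing partitions generating $B$, the expectations onto $P'\cap M$ and onto $P''$ both converge strongly to $\mathbb E_B$ on $L^2(M)$. For $p\in P$, the vectors $p\mathbb E_{P''}(x)$ and $p\mathbb E_{P''}(y)$ are parallel, so
$$
\sum_{p\in P}|pxp\wedge pyp|\leq\nm{(\mathbb E_{P'\cap M}-\mathbb E_{P''})x}\nm{y}+\nm{x}\nm{(\mathbb E_{P'\cap M}-\mathbb E_{P''})y}.
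$$
Fix a refinement $P_1$ of $P_0$ in $B$ for which the left hand side is less than $\epsilon/2$.

For a refinement $P$ of $P_1$ in $N$, let $\F_P$ be the list of the pairs $(pxq,pyq)$, where $p,q\in P$ lie under different members of $P_1$. By Lemma \ref{Area},
$$
\delta_P(x,y)\leq\epsilon/2+\delta(\F_P).
$$
Label each member of $P$ `left' or `right', and let $\mathcal G$ consist of those pairs of $\F_P$ for which $p$ is left and $q$ is right. Under a uniformly random labelling each pair belongs to $\mathcal G$ with probability $1/4$, so some labelling has $\delta(\mathcal G)\geq\delta(\F_P)/4$. Let $(e_i)$ and $(f_j)$ be the partitions in $P'\cap N$ given by Lemma \ref{Proj} for $\mathcal G$. Form $\widetilde P$ by splitting each left projection $p$ into the $pe_i$, and each right projection $q$ into the $qf_j$. The contribution of $\mathcal G$ is multiplied by at most $1-c_1$, and that of the remaining pairs does not increase, by Lemma \ref{Area}. Hence
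$$
\delta(\F_{\widetilde P})\leq(1-c_1/4)\delta(\F_P).
$$
Finitely many repetitions give $\delta(\F_P)<\epsilon/2$, as we wanted.

Now let $(\xi_m)$ be a dense sequence in $L^2(M)$. Since $\delta_P$ does not increase under refinement, we can find increasing partitions $(P_n)$ in $N$ with $\delta_{P_n}(\xi_m,\xi_{m'})\to0$ for all $m,m'$. Let $A$ be the abelian algebra they generate, and decompose $L^2(M)=\int_Y^\oplus H_t\,dt$ over $\Aa=(A\cup JAJ)''=L^\infty(Y)$. The projections $pJqJ$, for $p,q\in P_n$, divide $Y$ into finitely many sets. The Gram matrix of $(p\xi_mq,p\xi_{m'}q)$ is the integral over the corresponding set of the Gram matrices in the fibres. As $\det^{1/2}$ is concave and homogeneous,
$$
\int_Y|\xi_m(t)\wedge\xi_{m'}(t)|\,dt\leq\delta_{P_n}(\xi_m,\xi_{m'})\to0.
$$
The $\xi_m(t)$ span a dense subspace of almost every $H_t$, so these spaces have dimension at most one and $\Aa$ is maximal abelian. Finally, any $z\in A'\cap M$ lies in $\Aa'=\Aa$. Therefore $z=z1\in\overline{\Aa1}=L^2(A)$, and $A$ is a masa of $M$.
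\end{proof}

\begin{proof}[Proof of Theorem \ref{Law}]
A simple masa gives $\kappa(M)=1$, by Lemma \ref{Lower}. Suppose that $\kappa(M)>0$. As $M$ is a factor, the bimodule maps on $L^2(M)$ are scalars, so Proposition \ref{Sep} applies to every list $\F$ of balanced pairs. For such a list $\delta(\F)=\sum_\alpha\nm{x_\alpha}\nm{y_\alpha}$, and we obtain a measurement with
$$
\delta_\Omega(\F)\leq\big(1-\kappa(M)^2/80000\big)\delta(\F).
$$
Proposition \ref{Build}, with $N=M$, now gives a simple masa.
\end{proof}

The weak s-thin factors of \cite[Definition 3.7]{Popa} are those which satisfy the hypothesis of Lemma \ref{Lower} with $d=1$ and $A=B$. Theorem \ref{Law} therefore has the following consequence.

\begin{cor}
A separable \IIi factor satisfying the hypothesis of Lemma \ref{Lower}, for some $d$, has a simple masa. In particular, every weak s-thin separable factor is s-thin.
\end{cor}

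\begin{proof}[Proof of Theorem \ref{Main1}(i)]
If $M$ has a simple masa, then $\kappa(N)>0$ by Lemmas \ref{Lower} and \ref{Index}, so $N$ has one by Theorem \ref{Law}. Conversely, suppose that $N$ has a simple masa. The basic construction $\langle M,e_N\rangle$ is an amplification of $N$, so it has a simple masa by Theorem \ref{PopaThm}(ii). It contains $M$ with finite index \cite{Jones}, and the first part applies.
\end{proof}

\section{Regular inclusions}\label{Regular}
Part (ii) of Theorem \ref{Main1} is a special case of the next result, by Lemma \ref{Lower}. Neither algebra is required to be a factor.

\begin{thm}\label{Reg}
Let $M$ be diffuse, and let $N$ be a regular subalgebra of $M$ with $N'\cap M\subset N$. If $\kappa(N)=1$, then $N$ contains a simple masa of $M$.
\end{thm}
\begin{proof}
All measurements in this proof are in $N$. By Proposition \ref{Build}, it suffices to show that $\inf_\Omega\delta_\Omega(\F)=0$ for every list $\F$ in $L^2(M)$. Call a pair $(H_1,H_2)$ of $N$-subbimodules of $L^2(M)$ \emph{good} if this holds for all lists with first entries in $H_1$ and second entries in $H_2$. For a unitary $u$ normalising $N$, put $H(u)=L^2(N)u$. We claim that $(H(u),H(u))$ and $(H(u),H(u)^\perp)$ are good.

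Take first $u=1$. The first pair is good by Lemma \ref{One}. For the second, a bimodule map $T:L^2(N)\to L^2(N)^\perp$ sends $1$ to an $N$-central vector. Such vectors lie in $L^2(N'\cap M)\subset L^2(N)$, so $T=0$. Thus Proposition \ref{Sep} applies to any list with $x_\alpha\in L^2(N)$ and $y_\alpha\perp L^2(N)$. The pairs $(K_\omega x_\alpha,K_\omega y_\alpha)$ form another list of this kind, so we can apply the proposition repeatedly and compose the resulting measurements. In this way $\sum_{\alpha,\omega}\nm{K_\omega x_\alpha}\nm{K_\omega y_\alpha}$, which dominates $\delta_\Omega(\F)$, becomes as small as we please.

For general $u$, right multiplication by $u$ is a unitary taking $L^2(N)$ onto $H(u)$, and
$$
k_i(\xi u)(u^*l_ju)=(k_i\xi l_j)u.
$$
Since $((k_i),(u^*l_ju))$ is again a measurement in $N$, the claim follows.

Now let $\F$ be any list. By regularity the spaces $H(u)$ span a dense subspace of $L^2(M)$. The estimates of Lemma \ref{Area} are uniform in $\Omega$, so we may assume that each $x_\alpha$ is a finite sum of vectors from these spaces. For a summand in $H(u)$, split $y_\alpha$ into its components in $H(u)$ and $H(u)^\perp$. This gives lists $\F_1,\dots,\F_m$, each belonging to a good pair, with
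$$
\delta_\Omega(\F)\leq\delta_\Omega(\F_1)+\dots+\delta_\Omega(\F_m)
$$
for every $\Omega$. Fix $\epsilon>0$ and suppose that $\Omega_1,\dots,\Omega_{t-1}$ have been chosen. The images of the pairs of $\F_t$ under all the outcomes of $\Omega_{t-1}\cdots\Omega_1$ form a list belonging to the same good pair as $\F_t$. There is therefore a measurement $\Omega_t$ with $\delta_{\Omega_t\cdots\Omega_1}(\F_t)<\epsilon/m$. Later measurements preserve this inequality by Lemma \ref{Area}, so $\Omega=\Omega_m\cdots\Omega_1$ has $\delta_\Omega(\F)<\epsilon$.
\end{proof}

Theorem \ref{Reg} can be iterated. Given a masa $A$ in $M$, put $N_0=A$ and let $N_{k+1}$ be generated by the unitaries of $M$ which normalise $N_k$. This is the chain used by Tauer \cite{Tauer} to define the length of a masa, and $A$ is Cartan when $N_1=M$.

\begin{cor}
If a separable \IIi factor $M$ has a masa with $N_n=M$ for some $n$, then $M$ has a simple masa.
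\end{cor}
\begin{proof}
The algebra $A$ is a simple masa of itself, and $N_k'\cap N_{k+1}\subset A\subset N_k$. By Lemma \ref{Lower}, Theorem \ref{Reg} and induction, every $N_k$ has a simple masa.
\end{proof}

For Theorem \ref{Main2} we need one computation of $\kappa$. The algebra $Q$ will contain a relative commutant, so we must allow it to have a centre.

\begin{prop}\label{Tensor}
For every $Q$, we have $\kappa(Q\vt R)=1$.
\end{prop}
\begin{proof}
We show that $\inf_\Omega\Delta_\Omega(X)=0$ for each finite family $X$, using the properties of $\Delta_\Omega$ noted after (\ref{Defect}). By approximation we may assume that $X$ lies in $L^2(N)$, where $N$ is the tensor product of $Q$ and a matrix subalgebra of $R$. Then $Q\vt R=N\vt R_0$, with $R_0\cong R$.

We first deal with the centre $Z$ of $N$. The closed $Z$-module generated by $X$ is a finite orthogonal sum of cyclic modules. It therefore has generators $\xi_s$ with $\ip{a\xi_s}{\xi_t}=\delta_{st}\tau(az_s)$ for $a\in Z$, where the $z_s$ are projections in $Z$ and $\delta_{st}$ is the Kronecker symbol. Approximating again, we may suppose that the members of $X$ are combinations of the $\xi_s$ with coefficients in a finite dimensional subalgebra $Z_0\subset Z$ containing the $z_s$. For a minimal projection $z\in Z_0$, the family $zX$ then lies in the complex span of those $z\xi_s$ with $z\leq z_s$. Measurements chosen separately for the different $z$ can be multiplied by $z$ and combined into one. It is thus enough to treat a family $X=(x_1,\dots,x_r)$ in $L^2(N)$ with
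$$
\ip{ax_s}{x_t}=\delta_{st}\ip{ax_1}{x_1},\qquad a\in Z.
$$

The bimodule maps on $L^2(N)$ are the elements of $Z$, so Lemma \ref{Average} applies to the operators $\ip{\cdot}{x_t}x_s-\delta_{st}\ip{\cdot}{x_1}x_1$. Define $X_s$ from $x_s$ as in (\ref{Spread}), and let $L$ be the finite dimensional space spanned by the ranges of the $X_s$. Put $\rho=X_1X_1^*$, and define $V:\C^n\otimes\C^n\to\C^r\otimes L$ by $Vw=\sum_se_s\otimes X_sw$. Note that $\hs{V}=\hs{X}$. Given $\epsilon>0$, the lemma allows us to arrange that $\tc{VV^*-1\otimes\rho}<\epsilon$. The Powers--St{\o}rmer inequality \cite{PS} gives
\begin{equation}\label{Root}
\hs{(VV^*)^{1/2}-1\otimes\rho^{1/2}}^2<\epsilon.
\end{equation}

Take the polar decomposition $V=(VV^*)^{1/2}W$ and an orthonormal basis $(\eta_m)$ of $L$. Let $(w_o)$ consist of the vectors $W^*(e_t\otimes\eta_m)$ together with an orthonormal basis of $\ker V$, so that $\sum_ow_ow_o^*=1$. We have $VW^*=(VV^*)^{1/2}$, while $(1\otimes\rho^{1/2})(e_t\otimes\eta_m)$ is an elementary tensor. By (\ref{Root}), the squared distances from the vectors $Vw_o$ to the elementary tensors add up to less than $\epsilon$. In other words, the Gram matrices $G_o=(\ip{X_sw_o}{X_tw_o})_{s,t}$ satisfy
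\begin{equation}\label{Pure}
\sum_o\nm{G_o}>\hs{X}^2-\epsilon.
\end{equation}

Apply Theorem \ref{Inst} to the resolution $F_o=(w_ow_o^*)^{\mathsf T}$, embed $\mathbb M_d$ unitally in $R_0$, and set
$$
a_i=\sum_{k,k'}\sqrt{\mu_k\mu_{k'}}\,u_{k'}^*u_k\otimes A^i_{k'k},\qquad
b_j=\sum_{l,l'}\sqrt{\mu_l\mu_{l'}}\,u_lu_{l'}^*\otimes(B^j_{l'l})^{\mathsf T}.
$$
These operators are positive, because $A^i$ and the full transpose of $B^j$ are. They form two resolutions in $N\vt R_0$, and so give a measurement $\Omega$. The Gram matrix $G^{ij}$ of $K_{(i,j)}X$ has entries
$$
\ip{a_ix_sb_j}{x_t}=\sum_{k,l,k',l'}\ip{X_s(e_k\otimes e_l)}{X_t(e_{k'}\otimes e_{l'})}F^{ij}_{k'l',kl}=\Tr\big(X_t^*X_s(F^{ij})^{\mathsf T}\big).
$$
Hence $\sum_{o(i,j)=o}G^{ij}$ can be made arbitrarily close to $G_o$, for every $o$. By (\ref{Pure}), we can arrange that
$$
\sum_\omega\nm{K_\omega X}^2=\sum_{i,j}\nm{G^{ij}}\geq\sum_o\Big\|\sum_{o(i,j)=o}G^{ij}\Big\|>\hs{X}^2-\epsilon,
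$$
which says that $\Delta_\Omega(X)<\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Let $B=Q\vt R$ be regular in $M$, and let $N$ be generated by $B$ and $B'\cap M$. A unitary normalising $B$ also normalises $N$, so $N$ is regular, and $N'\cap M\subset B'\cap M\subset N$. Now $N$ is generated by the factor $R$ and the commuting algebra $Q_1=(Q\cup(B'\cap M))''$. Uniqueness of the trace on $R$ gives $\tau(ab)=\tau(a)\tau(b)$ for $a\in Q_1$ and $b\in R$, so $N\cong Q_1\vt R$. By Proposition \ref{Tensor} we have $\kappa(N)=1$, and Theorem \ref{Reg} applies.
\end{proof}

An infinite tensor power of a \IIi factor has the form $Q\vt R$, as one sees by splitting a copy of $\mathbb M_2$ from each tensor factor. Theorem \ref{Main2} therefore covers the Bernoulli crossed products $P^{\otimes G}\rtimes G$, for every separable \IIi factor $P$ and every countably infinite group $G$. It also covers the wreath-like products of I.~Chifan, D.~Drimbe and A.~Ioana, which leads to our last result.

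\begin{cor}
Every separable tracial von Neumann algebra embeds in a \IIi factor with property (T) which has a singular masa with Puk\'anszky invariant $\{1\}$.
\end{cor}
\begin{proof}
The proof of \cite[Theorem A]{CDI} embeds the given algebra in a property (T) factor $M$ which contains an infinite tensor power of a \IIi factor as a regular subfactor \cite[Section 3]{CDI}. By Theorem \ref{Main2}, $M$ has a simple masa, and by \cite[Theorem 0.2]{Popa} it then has a singular one.
\end{proof}

\end{document}
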